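\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Open Problem}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vis}{\operatorname{vis}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Simple Drawings of Complete Graphs:\\ Acyclic Links and Crossing-Free Hamiltonian Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Rafla's conjecture from 1988 together with two of its strengthenings. Every simple drawing of $K_n$ with $n\ge3$ contains
(1)~a crossing-free Hamiltonian cycle,
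(2)~a crossing-free Hamiltonian path between any two given vertices, and
(3)~a crossing-free spanning tree with any given tree degree sequence.
Each of them can be found inside a crossing-free subdrawing with at least $2n-3$ edges, which is best possible.
This removes the separability hypothesis from the Hamiltonicity theorems of Aichholzer, Orthaber, and Vogtenhuber.
The main step is to show that the crossing-free extensions of a plane subdrawing form an acyclic simplicial complex whenever the subdrawing is not $2$-connected.
\end{abstract}

\section{Introduction}

In a \emph{simple drawing} of a graph, the vertices are distinct points on the sphere and the edges are simple arcs that contain no vertex in their interior. Two edges meet at most once, in a shared end-vertex or in a crossing. A subdrawing without crossings is called \emph{crossing-free} or \emph{plane}. For straight-line drawings of $K_n$ one finds crossing-free spanning structures by sorting the points or by minimizing length. A simple drawing offers neither tool.

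\paragraph{Crossing-Free Hamiltonian Cycles and Paths.}
The central question in this area goes back to Rafla. Two stronger versions were proposed later.

\begin{conjecture}[Rafla \cite{rafla}]\label{c:cycle}
For $n\ge3$, each simple drawing of $K_n$ has a crossing-free Hamiltonian cycle.
\end{conjecture}

\begin{conjecture}[Aichholzer, Orthaber, and Vogtenhuber \cite{towards}]\label{c:path}
Any two vertices in a simple drawing of $K_n$ are joined by a crossing-free Hamiltonian path.
\end{conjecture}

\begin{conjecture}[Bergold, Felsner, M.~Reddy, Orthaber, and Scheucher \cite{convex}]\label{c:dense}
For $n\ge3$, each simple drawing of $K_n$ has a Hamiltonian crossing-free subdrawing with at least $2n-3$ edges.
\end{conjecture}

Conjecture~\ref{c:cycle} has been checked by computer for $n\le10$ \cite{sat} and proved for generalized twisted drawings with $n$ odd \cite{twisted}. Conjectures~\ref{c:cycle} and~\ref{c:path} hold for cylindrical and strongly c-monotone drawings \cite{towards}, and all three hold for generalized convex drawings \cite{convex}.

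The work closest to ours is that of Aichholzer, Orthaber, and Vogtenhuber \cite{separable}. They prove all three conjectures for \emph{separable} drawings, in which each edge extends to a simple closed curve that meets any other edge at most once. Their induction cuts the drawing along such a curve. They also exhibit drawings of $K_8$ in which no edge has one.

\paragraph{Plane Subdrawings of Arbitrary Simple Drawings.}
Following the work of Pach, Solymosi, and T\'oth \cite{pst}, research on unrestricted drawings concentrated on smaller structures. It led to crossing-free matchings of size $\Omega(\sqrt n)$ \cite{twisted} and crossing-free paths of length $\Omega(\log n/\log\log n)$ \cite{twisted,sukzeng}. On the structural side, Fulek and Ruiz-Vargas \cite{frv} showed that a vertex outside a connected plane subdrawing can be attached to it by two edges without creating a crossing. Garc\'ia, Pilz, and Tejel \cite{gpt} deduced that maximal plane subdrawings are $2$-connected.

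Crossing-free spanning trees with prescribed degrees are known to exist in straight-line drawings \cite{tamura,bms}.

\paragraph{Our Contribution.}
We prove Conjectures~\ref{c:cycle}, \ref{c:path}, and~\ref{c:dense} for all simple drawings. Section~\ref{s:basic} introduces the \emph{link} of a plane subdrawing, the simplicial complex of its crossing-free extensions. In Section~\ref{s:links} we show that the link is acyclic if the subdrawing is not $2$-connected (Theorem~\ref{t:links}). This is a homological version of the theorem of Garc\'ia, Pilz, and Tejel, which is the only result on simple drawings that we use.

In Section~\ref{s:trees} we deduce that every tree degree sequence is realized by a spanning tree inside a plane subdrawing with at least $2n-3$ edges (Theorem~\ref{t:trees}). For this we restrict the Eagon--Northcott complex \cite{en} of the matrix-tree determinant to plane subdrawings. The three conjectures follow in Section~\ref{s:ham} (Theorems~\ref{t:paths} and~\ref{t:cycles}). Section~\ref{s:open} lists open problems.

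\section{Basic Properties}\label{s:basic}

Let $\D$ be a simple drawing of $K_n$ with vertex set $V$. A \emph{plane graph} is a crossing-free set of edges of $\D$, viewed as a spanning subdrawing.

\begin{theorem}[{\cite[Theorem 3.1]{gpt}}]\label{t:gpt}
For $n\ge3$, every maximal plane graph in $\D$ is $2$-connected.
\end{theorem}

The \emph{link} $L(H)$ of a plane graph $H$ is the simplicial complex of all edge sets $X$ disjoint from $H$ for which $H\cup X$ is plane. For a complex $\Gamma$ and an edge set $Z$, we write $\Gamma\setminus Z$ for the subcomplex of simplices disjoint from $Z$.

Chains have rational coefficients. A simplex with $j$ edges has degree $j$, and the empty simplex is included. Since the word cycle is needed for graphs, we call a chain $z$ \emph{closed} if $\partial z=0$. It \emph{bounds} if $z=\partial c$ for some chain $c$. A complex is \emph{acyclic} if all closed chains bound. Thus a cone is acyclic, but $\{\emptyset\}$ is not. An inclusion is an \emph{equivalence} if it induces an isomorphism in homology. A chain \emph{avoids} a vertex if none of its edges ends there.

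We often \emph{sort} simplices by a parameter that is monotone under inclusion. This filters the chain complex. Each \emph{part} is a chain complex in which $\partial$ omits the terms that leave the part. If no part has homology in degree $j$, then neither does the whole complex.

\begin{observation}\label{o:push}
Let $z$ be a closed chain of $\Gamma$ that bounds in a larger complex $\Gamma'$. If no simplex of $\Gamma'$ outside $\Gamma$ contains an edge of a set $P$, then $z$ is homologous in $\Gamma$ to a closed chain without edges of $P$.
\end{observation}

Indeed, if $z=\partial c$ and $c_0$ is the part of $c$ in $\Gamma$, then $z-\partial c_0$ is such a chain.

\begin{lemma}\label{l:delete}
Let $H$ be plane and let $Z,Z'$ be disjoint sets of edges outside $H$. Let $X$ range over simplices of $L(H)$.
\begin{enumerate}
\item[(a)] If $L(H\cup X)$ is acyclic for all $X\subseteq Z$, then $L(H)\setminus Z$ is acyclic.
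\item[(b)] If $L(H\cup X)$ is acyclic for all $X\subseteq Z\cup Z'$ that meet $Z'$, then $L(H)\setminus(Z\cup Z')\subseteq L(H)\setminus Z$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Sort $L(H)$ by the intersection $X$ with $Z$. The part of $X$ is a shifted copy of $L(H\cup X)\setminus Z$, and the part of $\emptyset$ is a subcomplex. So (a) follows by downward induction on $|H|$. For (b), sort $L(H)\setminus Z$ by the intersection with $Z'$ and apply (a).
\end{proof}

\begin{lemma}\label{l:leaf}
If $n\ge3$ and $H$ has a vertex $y$ of degree at most one, then $L(H)$ is acyclic.
\end{lemma}

\begin{proof}
Sort by the set $G$ of edges not incident to $y$. By Theorem~\ref{t:gpt}, some edge at $y$ can be added to $H\cup G$. Edges at $y$ do not cross each other, so each part is a shifted copy of a full simplex on a non-empty set.
\end{proof}

\begin{lemma}\label{l:avoid}
Let $H$ be plane, let $N$ be the set of its edges at a vertex $y$, and let $Z$ be a set of edges outside $H$. Suppose that
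\begin{enumerate}
\item[(i)] the complex $K=L(H-y)\setminus Z$, formed in the drawing $\D-y$, is acyclic, and
\item[(ii)] the complex $L((H-y)\cup U)\setminus Z$, formed in $\D$, is acyclic for all $U\subsetneq N$.
\end{enumerate}
Then every closed chain of $L(H)\setminus Z$ that avoids $y$ bounds in $L(H)\setminus Z$.
\end{lemma}

\begin{proof}
For $G\in K$, let $\vis(G)$ be the set of edges at $y$ that are not in $Z$ and cross no edge of $(H-y)\cup G$. Let $\Sigma_U$ be the part of $K$ with $\vis(G)=U$. For $U\subseteq N$, sort $L((H-y)\cup U)\setminus Z$ by the set $G$ of edges not at $y$. The simplices with $\vis(G)\ne U$ form an acyclic subcomplex, as in the previous proof, and the quotient is $\Sigma_U$. Hence $\Sigma_U$ is acyclic for $U\subsetneq N$, and the projection $L(H)\setminus Z\to\Sigma_N$ is an isomorphism in homology.

A closed chain that avoids $y$ lies in $K$ and bounds there. So it bounds in the quotient of $K$ given by $\vis(G)\subseteq N$. Its image lies in the subcomplex $\Sigma_N$ of this quotient, and all other parts are acyclic. Thus the image bounds in $\Sigma_N$.
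\end{proof}

For a face $f$ of $H$, let $L(f)$ be the complex of crossing-free sets of edges inside $f$. Then $L(H)$ is the join of all $L(f)$, so it is acyclic if one of them is. To \emph{saturate} $f$ means to add a maximal simplex of $L(f)$. If we saturate all faces except $f$, the link becomes $L(f)$.

A \emph{corner} is an occurrence of a vertex on a boundary walk of $f$. An edge inside $f$ ends in two definite corners. A corner is \emph{repeated} if its vertex has another corner on the walk, and \emph{single} otherwise. We identify single corners with their vertices. A \emph{run} is a sequence of consecutive repeated corners.

By planarity, two corners of one vertex never alternate with two corners of another. Considering an innermost repeated pair, we see that there is a single corner between any two corners of the same vertex. In particular, the corners of a run belong to distinct vertices.

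\begin{lemma}\label{l:run}
Let $R$ be a non-empty run on a face $f$ of $H$, and let $X\in L(f)$ consist of edges with an end in $R$. Then $H\cup X$ is not $2$-connected.
\end{lemma}

\begin{proof}
Order $R$ from left to right. For $c\in R$ fix another corner $c^*$ of the same vertex. It lies outside $R$, and $c,c^*$ split the walk into a left and a right side of $c$. Suppose that $H\cup X$ is $2$-connected. Then the two sides are joined by a path $\pi_c$ that consists of edges of $X$ and of other components of $H$, and meets the walk only in its ends. Such a path either has both ends in $R$ or is one edge with exactly one end in $R$.

Call $c$ \emph{covered} if some path of the first kind has its ends strictly to the left and to the right of $c$. The first and last corners of $R$ are uncovered. For uncovered $c$, the path $\pi_c$ is of the second kind, and by planarity its end in $R$ is uncovered. This end is to the right of $c$ if $c$ is first, and to the left if $c$ is last. So there are consecutive uncovered corners $c<d$ such that $\pi_c$ starts at or after $d$ and $\pi_d$ starts at or before $c$. The edge $\pi_c$ leads to the left side of $c$, and $\pi_d$ to the right side of $d$. Since $c,d,d^*,c^*$ occur in this cyclic order, the ends of the two edges alternate. Hence they cross, a contradiction.
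\end{proof}

Finally, we need the homology of two-dimensional posets; see \cite{clm} for their homotopy type. We call the coordinates of $\mathbb Z^2$ \emph{row} and \emph{column}, and order $\mathbb Z^2$ componentwise.

\begin{lemma}\label{l:grid}
For a finite set $P\subseteq\mathbb Z^2$, consider the complex of totally ordered subsets of $P$. Its homology in degree $d$ is generated by products $(p_1-p_1')\cdots(p_d-p_d')$, where $p_s$ and $p_s'$ are incomparable and both lie below $p_{s+1}$ and $p_{s+1}'$.
\end{lemma}

\begin{proof}
For $P=\emptyset$ take the empty product. Otherwise list the minimal elements $\mu_1,\mu_2,\dots$ by row. The complex is the union of the cones $P_{\ge\mu_i}$. The cone $P_{\ge\mu_{i+1}}$ meets the union of the earlier ones in the complex of $P_i=P_{\ge\mu_i}\cap P_{\ge\mu_{i+1}}$. By the Mayer--Vietoris sequence, the homology is generated by chains $(\mu_i-\mu_{i+1})z$ with $z$ closed in $P_i$. Apply induction to $P_i$.
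\end{proof}

Such a product meets at most $2d$ columns and, if $d\ge1$, at least $d+1$ rows.

\section{Acyclic Links}\label{s:links}

\begin{theorem}\label{t:links}
Let $n\ge3$ and let $H$ be a plane graph in $\D$ that is not $2$-connected. Then $L(H)$ is acyclic.
\end{theorem}

Throughout this section we assume that $\D$ is a counterexample with $n$ minimal. We call a plane graph \emph{critical} if it is not $2$-connected and its link is not acyclic. By Lemma~\ref{l:leaf}, critical graphs have minimum degree at least two, so $n\ge5$.

We first show that a closed chain that does not bound must use almost every vertex. We then choose a smallest cycle hanging at one vertex and reach a contradiction in an annulus around it.

\begin{lemma}\label{l:outer}
Every critical graph has a face that is incident with all vertices.
\end{lemma}

\begin{proof}
A critical graph has a face $f$ whose boundary is not a cycle. The set $W$ of vertices on $f$ has at least three elements. In the drawing induced by $W$, take the boundary of $f$ and saturate all other faces. The resulting graph is not $2$-connected and has link $L(f)$. If $W\ne V$, then $L(f)$ is acyclic by the choice of $n$, a contradiction.
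\end{proof}

\begin{corollary}\label{c:run}
In the situation of Lemma~\ref{l:run}, suppose that an edge of $X$ separates two single corners of the walk. Then $L(H\cup X)$ is acyclic.
\end{corollary}

\begin{proof}
No face of $H\cup X$ inside $f$ contains both corners. Any other face lies on one side of a closed curve through $f$ and a repeated vertex, so it also misses a vertex. Apply Lemmas~\ref{l:run} and~\ref{l:outer}.
\end{proof}

\paragraph{Unused Vertices.}
The next lemma extends the deletion of a vertex of degree two in the proof of Theorem~\ref{t:gpt} in \cite{gpt}.

\begin{lemma}\label{l:unused}
Let $H$ be a connected plane graph that is not $2$-connected, with a face $f$ incident with all vertices. On $f$, let $y',y$ be consecutive single corners, followed by a possibly empty run $R$ and a single corner $w$. Let $Z$ be empty, or a set of edges inside $f$ with all ends in an interval $J$ of the walk. Here $J$ starts and ends at corners of the same vertex and is disjoint from $R\cup\{y',y,w\}$.

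Then every closed chain $z$ of $L(f)\setminus Z$ that avoids $y$ and the corners of $R$ bounds in $L(f)\setminus Z$.
\end{lemma}

\begin{proof}
Edges of $Z$ cut off only corners in the interior of $J$. As corners do not alternate, adding such edges keeps every repeated corner outside $J$ repeated. It also preserves the cut vertex at the ends of $J$. So Lemma~\ref{l:run} and Corollary~\ref{c:run} apply to runs outside $J$ after adding any edges of $Z$, and we use this without further mention.

If $R\ne\emptyset$ and the edge $yw$ lies inside $f$, then it crosses no edge of $z$, so $z$ bounds. Assume that this is not the case.

Delete all edges at $y$ except $yy'$. This merges $f$ with the other faces at $y$ into a face $g$. Saturate all faces except $g$ and call the result $H_1$. The new corners of $g$ are repeated, because all vertices lie on $f$. So $g$ has a run $R^*$ between $y$ and $w$, which starts with a second corner of $y'$ and ends with $R$. Call an edge inside $g$
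\begin{itemize}
\item \emph{short} if both of its ends are in $R^*\cup\{y,w\}$,
\item \emph{long} if it is not short and has an end in $R^*$, and
\item \emph{far} otherwise.
\end{itemize}
Long edges separate $y$ from $w$, and short edges do not cross far ones. The region added to $f$ can be entered only across one deleted edge, and at most once. So an edge that meets this region is short or long. Hence the far edges are exactly the edges inside $f$ with no end in $R$. They span a subcomplex $\Phi$ of $L(f)$, and it suffices to show that $z$ bounds in $\Phi\setminus Z$.

Let $Y$ be a maximal crossing-free set of short edges not incident to $y$. Let $N$ consist of $yy'$ and all short edges at $y$ that cross no edge of $Y$. For $U\subseteq N$ put $G_U=(H_1\setminus\{yy'\})\cup Y\cup U$.

Suppose that $yy'\in U$. Deleting the long edges from $L(G_U)\setminus Z$ is an equivalence, by Corollary~\ref{c:run} for the run $R^*$ and Lemma~\ref{l:delete}(b). (If $yw\in U$, no long edge is present.) What remains is the join of $\Phi\setminus Z$ with the full simplex on $N\setminus U$. Thus $L(G_N)\setminus Z$ is equivalent to $\Phi\setminus Z$, and $L(G_U)\setminus Z$ is acyclic for $U\ne N$.

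If $|U|\le1$, then $L(G_U)\setminus Z$ is acyclic by Lemmas~\ref{l:leaf} and~\ref{l:delete}(a). In particular we are done if $|N|=1$.

Suppose that $yy'\notin U$ and $|U|\ge2$. In the face of $G_U$ that contains the edge $yy'$, the corners $y$ and $y'$ are single. The corners that $yy'$ cuts off come from $R^*$ and form a run. Every edge that crosses $yy'$ ends in this run and separates $y$ from $y'$. So deleting these edges is an equivalence, and it leaves a cone with apex $yy'$.

We have verified condition (ii) of Lemma~\ref{l:avoid} for $G_N$. For (i), let $X\subseteq Z$ be crossing-free. The graph $G_N\cup X$ is not $2$-connected. If $yw\notin N$, this is Lemma~\ref{l:run}. If $yw\in N$, then $R=\emptyset$ and $f$ is a face of $G_N$. Since $y$ has degree at least two, $(G_N\cup X)-y$ is not $2$-connected either. So (i) follows from the choice of $n$ and Lemma~\ref{l:delete}(a). Hence $z$ bounds.
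\end{proof}

\paragraph{A Smallest Pendant Set.}
A set $A$ with $1\le|A|\le n-2$ is \emph{pendant} in a graph if it has at most one neighbor outside $A$.

\begin{lemma}\label{l:connect}
In a disconnected critical graph $H$, every component has a vertex $v$ such that $H\cup X$ is critical for some non-empty set $X$ of edges at $v$.
\end{lemma}

\begin{proof}
The component is outerplanar by Lemma~\ref{l:outer}, so it has a vertex $v$ of degree two. As $H-v$ is disconnected, no graph $H\cup X$ is $2$-connected. If none is critical, then by Lemma~\ref{l:delete}(b) every homology class of $L(H)$ has a representative that avoids $v$. This representative bounds by Lemmas~\ref{l:avoid} and~\ref{l:leaf} and the choice of $n$, a contradiction.
\end{proof}

Consequently, connected critical graphs exist. Let $m\ge2$ be the smallest size of a pendant set in such a graph. Applying Lemma~\ref{l:connect} repeatedly to one component gives the second half of the following statement.

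\begin{observation}\label{o:small}
The link of a plane graph is acyclic if the graph is connected and has a pendant set of fewer than $m$ vertices, or if it has exactly two components and one of them has at most $m$ vertices.
\end{observation}

In a connected critical graph, an inclusion-minimal pendant set and its neighbor induce a $2$-connected subgraph. By Lemma~\ref{l:outer}, this subgraph is bounded by a cycle through all of its vertices. The pendant vertices are consecutive single corners on the face incident with all vertices.

Fix such a cycle $C=(a_0,a_1,\dots,a_m)$ for a pendant set of size $m$. Its \emph{disc} is the side without vertices. Let $B$ be the set of vertices not on $C$, so $|B|\ge2$. An \emph{outer chord} is a chord of $C$ that lies outside the disc. A plane graph containing $C$ and an outer chord has no face incident with all vertices. Its link is therefore acyclic unless it is $2$-connected.

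Consider all connected critical graphs that consist of $C$, some edges in the disc, a plane graph $F$ on $B$, and a set $U$ of edges from one vertex of $C$ to $B$. Choose one with $F$ maximal. From now on $F$ is fixed.

\begin{lemma}\label{l:Fconn}
The graph $F$ is connected.
\end{lemma}

\begin{proof}
Take such a critical graph $H$ with $U$ maximal, say with $U$ at $a_0$. Let $f$ be its face incident with all vertices. We may assume that the other faces are saturated. Delete from $L(f)$ all outer chords, all edges at $a_0$, and all edges within $B$. By the maximality of $F$ and $U$ and Lemma~\ref{l:delete}(b), this is an equivalence.

The face $f$ is a disc. So what remains is a complex as in Lemma~\ref{l:grid}, whose rows are $a_1,\dots,a_m$ and whose columns are the corners of $B$. Hence some closed chain $z$ does not bound in $L(f)$ and uses at most $2(m-1)$ corners of $B$ and no corner of $a_0$.

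Suppose that $F$ has two distinct components. They contain inclusion-minimal pendant sets $A_1$ and $A_2$ of $H$, each of size at least $m$. By Lemma~\ref{l:unused} with $Z=\emptyset$, the chain $z$ uses every corner of $A_i$ other than the first and the last. At each of the two ends of $A_i$, it uses the end corner or a corner of the adjacent run. At most one run is adjacent to both $A_1$ and $A_2$. Thus $z$ uses at least $2m-1$ corners of $B$, a contradiction.
\end{proof}

\paragraph{The Annulus.}
By Lemma~\ref{l:Fconn}, $C$ and $F$ bound an annulus. An \emph{arc} is an edge inside it that joins $C$ to $B$. Let $k$ be the length of the boundary walk of $F$. In the universal cover, number the corners on both sides by integers, such that corner $i$ on the side of $C$ belongs to $a_{i\bmod(m+1)}$. An arc then is a point $(i,j)$ of $\mathbb Z^2$ modulo $(m+1,k)$, with row $i$ and column $j$. Because $\D$ is simple, two arcs cross if and only if they have incomparable lifts.

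For a set $U$ of arcs at one vertex of $C$, let $\Omega(U)$ be the subcomplex of $L(C\cup F\cup U)$ spanned by arcs. If $U\ne\emptyset$ and the disc is saturated, then the inclusion of $\Omega(U)$ into the link is an equivalence. This follows from the maximality of $F$ and Lemma~\ref{l:delete}(b).

\begin{lemma}\label{l:rows}
Let $y$ be a vertex of $C$. In each of the following cases, every closed chain of $\Omega(U)\setminus Z$ that avoids $y$ bounds in $\Omega(U)\setminus Z$.
\begin{enumerate}
\item[(a)] $U\ne\emptyset$ and $Z$ are disjoint sets of arcs at one vertex of $C$ other than $y$.
\item[(b)] $U=\emptyset$, and $Z$ is a set of arcs at $y$.
\item[(c)] $y=a_0$, $U=\{(1,j)\}$, and $Z=\{(0,j)\}$ for two arcs $(0,j)$ and $(1,j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $y=a_0$. To $C\cup F\cup U$ add a maximal crossing-free set of edges in the disc that are not incident to $y$. Then add all edges at $y$ that still fit into the disc. Call the result $H$, and let $N$ be its set of edges at $y$. Let $Z^+$ consist of $Z$ and all edges within $B$ that are not in $F$. In case (c), let $b$ be the vertex of column $j$, and also put all edges at $b$ that cross $C$ into $Z^+$.

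In $H\cup Z^+$, all edges between $C$ and $B$ have a common vertex. Hence deleting the outer chords from $L(H)\setminus Z^+$ is an equivalence, and it leaves $\Omega(U)\setminus Z$. For the same reason, condition (i) of Lemma~\ref{l:avoid} holds for $H$ and $Z^+$ by the choice of $n$.

For (ii), let $G$ arise from $H$ by deleting a non-empty set of edges at $y$. If $C\subseteq G$, then no edge of $L(G)$ crosses a deleted edge, so $L(G)\setminus Z^+$ is a cone. Otherwise the subgraph of $G$ on the vertices of $C$ is not $2$-connected. By Lemma~\ref{l:delete}(a), it suffices to show that $L(G\cup X)$ is acyclic for all $X\subseteq Z^+$ with $G\cup X$ plane. By Lemma~\ref{l:leaf}, we may assume that $y$ has degree at least two in $G\cup X$.

\emph{Case (a).} The graph $G\cup X$ is connected. The vertices of $C$ attach to $B$ at one vertex only and do not induce a $2$-connected graph. So there is a pendant set of fewer than $m$ vertices, and Observation~\ref{o:small} applies.

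\emph{Case (b).} If $X$ contains an arc, then either the same argument applies, or $a_1,\dots,a_m$ form one of two components. Observation~\ref{o:small} covers both possibilities.

Suppose that $X$ contains no arc, and by symmetry that $e=ya_m$ was deleted. In $G\cup X$, the edge $e$ joins two single corners and cuts off a run. Let $a_s$ be the vertex of this run next to $a_m$. Every edge that crosses $e$ ends in the run. Add a non-empty crossing-free set of such edges. If one of them has both ends on $C$, then it separates $y$ from $a_m$, and Corollary~\ref{c:run} applies. Otherwise the graph becomes connected and has the pendant set $\{a_{s+1},\dots,a_m\}$, so Observation~\ref{o:small} applies. Thus deleting the edges that cross $e$ from $L(G\cup X)$ is an equivalence, and it leaves a cone.

\emph{Case (c).} Here $y$ keeps at least one edge in $G$. Suppose first that $ya_m$ was deleted. Let $a_s$ be the neighbor of $a_m$ on the path that bounds the faces of $H$ at $y$ in the disc. An edge at $b$ could reach $\{a_{s+1},\dots,a_m\}$ through the disc only by crossing the edges that remain at $y$. So this set is pendant in $G\cup X$, and Observation~\ref{o:small} applies.

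Now suppose that $ya_m$ was kept and $ya_1$ was deleted. In this case we argue directly. Put $Z_0=Z^+\setminus\{yb\}$. It suffices to show that $L(G)\setminus Z_0$ and $L(G\cup\{yb\})\setminus Z_0$ are acyclic. Let $h\ge2$ be the smallest index of a neighbor $a_h$ of $y$ in $G$. The set $\{a_{h+1},\dots,a_m,y\}$ is pendant after adding any edges of $Z_0$ and has fewer than $m$ vertices. So the first complex is acyclic. In the second, an edge that crosses $ya_1$ would enter the empty triangle $y,a_1,b$ and end at $b$. All such edges are in $Z_0$, so this complex is a cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:links}]
Let $d$ be the smallest degree in which $\Omega(U)$ has homology for some non-empty set $U$ of arcs at one vertex. Let $\Omega^\circ(U)$ arise from $\Omega(U)$ by deleting all arcs at that vertex. Sorting by these arcs and using downward induction on $|U|$ gives
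\begin{equation}\label{e:low}
H_j(\Omega^\circ(U))=0\quad\text{for all }j<d\text{ and all such }U.
\end{equation}
It also shows that $H_d(\Omega^\circ(U))\to H_d(\Omega(U))$ is surjective. So we can fix $U\neq\emptyset$, say at $x=a_0$, and a closed chain $z$ of degree $d$ that avoids $x$ and does not bound in $\Omega(U)$.

Lift $U$ to row $0$. Let $q$ and $l$ be its smallest and largest column, and put $r=q+k$. The arcs of $z$ have rows in $[1,m]$ and columns in $[l,r]$. Let $f$ be the face of $C\cup F\cup U$ with the corners $x,a_1,\dots,a_m,x$ and the columns $r,\dots,l$. After saturating the disc this graph is critical. So $f$ is incident with all vertices, and $z$ does not bound in $L(f)$.

We distinguish whether row $1$ has an arc with column in $[q,l)$, or row $m$ has one with column in $(r,l+k]$, or neither. The first two situations are mirror images. In the first, let $(1,t)$ be such an arc with $t$ maximal.

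\medskip\noindent\emph{Case 1: $t>q$.}
Replace the arcs of $U$ that cross $(1,t)$ by $(1,t)$. The new graph has a face $f'$ with the corners $a_1,\dots,a_m,x$ and the columns $r,\dots,t$. As all vertices lie on $f$, the columns in $[t,l)$ form a run $I$ on $f'$. Let $t^*\in[l,r]$ be another corner of the vertex at $t$. Put $J=[t,t^*]$, and let $Z$ be the set of edges inside $f'$ that have an end in $I$ and both ends in $J$.

An edge inside $f'$ with no end in $I$ cannot cross $(0,l)$, since it would have to cross it twice. So such edges lie inside $f$, and $z$ does not bound in the complex that they span. An edge at $I$ that is not in $Z$ does not end at $a_1$, by the choice of $t$. It therefore separates $a_1$ from a single corner in $J$. By Corollary~\ref{c:run} and Lemma~\ref{l:delete}(b), $z$ does not bound in $L(f')\setminus Z$.

The columns $q$ and $t$ belong to different vertices. Otherwise the boundary walk of $F$ would have a single corner between them, and its vertex would be missing from $f$. Hence $t^*<r$. If the corner $r$ is repeated on $f'$, then its other corners lie in $(t^*,r)$, and a single corner comes before them. So the maximal run $R$ that follows $x$ on $f'$, which may be empty, and the next single corner $w$ are disjoint from $J$.

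Let $Z_1$ consist of $Z$, the edges at $x$, and the edges from $R$ to columns. Then $z$ lies in $L(f')\setminus Z_1$. Let $T$ be the set of edges from $R$ to $a_1,\dots,a_m$. Consider a crossing-free set $X\subseteq Z_1\cup T$ inside $f'$ that contains an edge $e\in T$. The edge $e$ separates $x$ from $w$. On the side of $w$, the corners of $R$ still form a run, and every edge of $X$ on that side is in $Z$ or ends in this run. By Lemmas~\ref{l:run} and~\ref{l:outer}, adding $X$ gives an acyclic link.

So by Lemma~\ref{l:delete}(b), $z$ is homologous in $L(f')\setminus Z_1$ to a chain that avoids $x$ and $R$. This chain bounds in $L(f')\setminus Z$ by Lemma~\ref{l:unused} with $y=x$ and $y'=a_m$, a contradiction.

\medskip\noindent\emph{Case 2: $t=q$.}
Let $\Gamma_2=\Omega(\{(1,q)\})\setminus\{(0,q)\}$. Its arcs have rows in $[1,m+2]$ and columns in $[q,r]$, and two of them cross exactly if they are incomparable. Let $\Gamma_1\subseteq\Gamma_2$ be spanned by the arcs in rows up to $m+1$. Let $\Gamma_0\subseteq\Gamma_1$ be spanned by those with column at least $l$. Then $z$ lies in $\Gamma_0\subseteq\Omega(U)$.

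An arc of $\Gamma_1$ outside $\Gamma_0$ has row at least $2$ and crosses all arcs of $\Gamma_1$ in row $1$. If $z$ bounded in $\Gamma_1$, then by Observation~\ref{o:push} it would be homologous in $\Omega(U)$ to a chain that avoids $a_1$. This contradicts Lemma~\ref{l:rows}(a). So $z$ does not bound in $\Gamma_1$.

By Lemma~\ref{l:rows}(c), $z$ bounds in $\Gamma_2$. Hence $\Gamma_2$ has arcs in row $m+2$; let $j<r$ be their largest column. Let $\Gamma\subseteq\Gamma_1$ be spanned by the arcs with column at most $j$. By Observation~\ref{o:push}, we have $z-z_1=\partial c$ with $z_1$ in $\Gamma$ and $c$ in $\Gamma_1$.

If $\Gamma_1$ has an arc in row $m+1$ with column at least $j$, then this arc crosses no arc of $\Gamma$, so $z_1$ bounds in $\Gamma_1$. Otherwise every simplex of $\Gamma_1$ with an arc at $x$ lies in $\Gamma$. Let $c'$ be the part of $c$ outside $\Gamma$. Then $z-\partial c'$ lies in $\Gamma$ and avoids $x$. Now $\Gamma$ is $\Omega(\{(1,q),(m+2,j)\})$ with some arcs at $a_1$ deleted. So $z-\partial c'$ bounds by Lemma~\ref{l:rows}(a). Either way $z$ bounds in $\Gamma_1$, a contradiction.

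\medskip\noindent\emph{Case 3: Row $1$ has no arc in $[q,l)$, and row $m$ has no arc in $(r,l+k]$.}
Let $\Gamma'=\Omega(\{(0,q)\})\setminus U$ and $\Gamma''=\Omega(\emptyset)\setminus U$. An arc of $\Gamma'$ outside $\Omega(U)$ has row in $[2,m]$ and column below $l$. So it crosses all arcs of $\Gamma'$ in row $1$. As in Case 2, it follows that $z$ does not bound in $\Gamma'$. By Lemma~\ref{l:rows}(b), it bounds in $\Gamma''$.

The arcs of $\Gamma''$ outside $\Gamma'$ have rows in $[1,m]$. Call them \emph{left} if their column is below $q$, and \emph{right} if it is above $r$. Every left arc crosses every right arc. Thus the quotient chain complex $\Gamma''/\Gamma'$ is the direct sum of a left and a right summand. The class of $z$ in $\Gamma'$ is the image of two classes of degree $d+1$, one in each summand, under the connecting map.

In the left summand, consider the simplices that contain an arc $(1,j)$ with $j\ge q$. They form a quotient complex, and all their left arcs are in row $1$. Sort them by their set $U'$ of arcs in row $1$. Then $|U'|\ge2$, and $U'$ crosses all arcs of $U$. So the part of $U'$ is $\Omega^\circ(U')$ shifted by $|U'|$. By \eqref{e:low}, the quotient has no homology in degree $d+1$. Hence the left class has a representative in which all arcs of row $1$ are left. Its image in $\Gamma'$ avoids $a_1$.

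The right summand is treated in the same way with row $m$. Here a right arc in row $m$ crosses all arcs of $U$ because its column exceeds $l+k$. The resulting image avoids $a_m$. Both images bound in $\Gamma'$ by Lemma~\ref{l:rows}(a). Hence so does $z$, which is the final contradiction.
\end{proof}

For $n=2$, the link of the empty graph is a cone. So disconnected plane graphs have acyclic links for all $n\ge2$. Lemma~\ref{l:delete}(a), applied to the drawing induced by $S\cup B$, now gives the following.

\begin{corollary}\label{c:bip}
Let $S$ and $B$ be disjoint non-empty sets of vertices, and let $H$ be a plane graph on $S$. Then the sets $X$ of edges between $S$ and $B$ for which $H\cup X$ is plane form an acyclic complex.
\end{corollary}

\section{Crossing-Free Spanning Trees}\label{s:trees}

\begin{theorem}\label{t:trees}
Let $\D$ be a simple drawing of $K_n$ with $n\ge2$, and let $(\delta_v)_{v\in V}$ be positive integers with sum $2n-2$. Then some plane graph in $\D$ with at least $2n-3$ edges contains a spanning tree in which every vertex $v$ has degree $\delta_v$.
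\end{theorem}

We may assume that $n\ge3$. We encode a spanning tree $T$ by the monomial $\prod_v y_v^{\deg_T(v)-1}$ and show that the plane trees yield all monomials of degree $n-2$. The cohomological argument is of a type familiar from Castelnuovo--Mumford regularity \cite{glp}.

We work on the projective space $\mathbb P^{n-1}$ over $\Q$ with coordinates $y_v$. Recall that $H^i(\OO(j))=0$ unless $i=0$ and $j\ge0$, or $i=n-1$ and $j\le-n$ \cite[Theorem III.5.1]{hartshorne}. For a non-empty set $S\subseteq V$, let $O_S$ be the open set on which $y_v\ne0$ for all $v\in S$.

Take further variables $t_v$. Define sheaves $\mathcal S_i$ by $\mathcal S_0=\OO$ and the exact sequences
\begin{equation}\label{e:euler}
0\to\Sym^{i-1}(\Q^V)\otimes\OO(-i-1)\to\Sym^i(\Q^V)\otimes\OO(-i)\to\mathcal S_i\to0,
\end{equation}
where the first map is multiplication by $\sum_v y_vt_v$. A section of $\mathcal S_i$ over $O_S$ is thus a form of degree $i$ in the $t_v$, with coefficients of degree $-i$ in the $y_v$, taken modulo $\sum_v y_vt_v$.

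Orient and order the edges of $K_n$. For $i\ge0$, let $\K_i$ be the direct sum of copies $[G]\,\mathcal S_i$, one for each plane graph $G$ with $n-1+i$ edges. With the usual simplicial signs, put
\[
\partial\bigl([G]\,\psi\bigr)=\sum_{uv\in G}\pm\,[G\setminus\{uv\}]\,\Bigl(y_u\frac{\partial}{\partial t_v}-y_v\frac{\partial}{\partial t_u}\Bigr)\psi .
\]
The operators in parentheses commute and annihilate $\sum_v y_vt_v$. So $\K$ is a complex of sheaves.

Let $e_v$ be the unit vectors of $\Q^V$. For a graph $G$ with $n-1$ edges, form the matrix with the columns $y_ue_v-y_ve_u$ for $uv\in G$. Delete the row of a fixed vertex $s_0$, take the determinant, and divide by $y_{s_0}$. The result $\varepsilon[G]$ is $\pm\prod_v y_v^{\deg_G(v)-1}$ if $G$ is a tree, and zero otherwise. This defines a map $\varepsilon\colon\K_0\to\OO(n-2)$. The $n$ rows of the matrix are linearly dependent for every graph, so Laplace expansion gives $\varepsilon\partial=0$.

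The complex $\K$ need not be exact, but it has enough exact local subcomplexes. For a non-empty set $S\subseteq V$, let $\M_S$ be the span of the sections
\[
[G]\,\prod_{v\in V} y_v^{\,1-\deg_G(v)+\beta_v}\,t_v^{\beta_v},\qquad \beta\in\mathbb N^V,\quad |\beta|=|G|-n+1,
\]
of $\K(2-n)$ over $O_S$, subject to two conditions. Every edge of $G$ must have an end in $S$, and $\deg_G(v)-\beta_v\le1$ must hold for all $v\notin S$. Then $\M_S$ is a subcomplex, $\varepsilon$ maps its degree-zero part to $\Q$, and $\M_S\subseteq\M_{S'}$ for $S\subseteq S'$.

\begin{lemma}\label{l:carrier}
The homology of $\M_S$ is concentrated in degree zero, and $\varepsilon$ maps it isomorphically to $\Q$.
\end{lemma}

\begin{proof}
Fix $s\in S$ and put $B=V\setminus S$. The star at $s$ shows that $\varepsilon\ne0$ on $\M_S$. So it suffices to show that the homology is one-dimensional and lies in degree zero.

Use $\sum_v y_vt_v=0$ to eliminate $t_s$. This gives a basis of $\M_S$ that consists of the pairs $(G,\beta)$ as above with $\beta_s=0$. After dividing each basis element by $\prod_v\beta_v!$, we have
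\[
\partial(G,\beta)=\sum_{uv\in G}\pm\bigl((G\setminus\{uv\},\beta-e_v)-(G\setminus\{uv\},\beta-e_u)\bigr),
\]
where terms with a negative entry are omitted. We may assume that the edges between $S$ and $B$ point to $B$, come last, and are ordered by their end in $B$.

\emph{Removing $B$.} The numbers $c_v=\deg_G(v)-\beta_v\le1$ for $v\in B$ do not increase under $\partial$. Sort by them, and within each part sort by the subgraph $H$ of $G$ on $S$. The resulting pieces are direct sums over the restriction of $\beta$ to $S$. Each summand is the chain complex of those sets $X$ of edges between $S$ and $B$ that keep $H$ plane and cover $B_1=\{v:c_v=1\}$. Denote it by $\Psi(B,B_1)$. For $v\in B_1$ there is an exact sequence
\[
0\to\Psi(B-v,B_1-v)\to\Psi(B,B_1-v)\to\Psi(B,B_1)\to0 .
\]
Corollary~\ref{c:bip} and induction on $|B_1|$ show that $\Psi(B,B_1)$ is acyclic for $B_1\ne B$. Hence for $B_1=B$ the connecting maps are isomorphisms, and $\Psi(B,B)$ has one-dimensional homology in degree $|B|$. This homology is detected by the map that sends $X$ to $1$ if it has exactly one edge at each vertex of $B$, and to $0$ otherwise.

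These maps together form a chain map from the part in which all $c_v=1$ to a complex $E$, and it is an isomorphism in homology. The complex $E$ has as its basis the pairs $(H,\beta)$ with $H$ a plane graph on $S$, $\beta\in\mathbb N^{S-s}$, and $|\beta|=|H|-|S|+1$. Its differential is given by the formula above.

\emph{The complex $E$.} Augment $E$ by the map to $\Q$ that sends $(H,0)$ to the determinant of the incidence matrix of $H$ without row $s$. We must show that the augmented complex $\tilde E$ is acyclic. For a plane graph $G$ on $S$, let $\tilde E(G)$ be the subcomplex given by $H\subseteq G$, together with $\Q$.

If $G$ is connected, then its incidence map $\Q^G\to W=\Q^{S-s}$ is surjective. Splitting off the kernel turns $\bigwedge\Q^G\otimes\Sym W^*$ into the tensor product of the exterior algebra of the kernel with a Koszul complex. The homology of the latter is $\bigwedge^{|S|-1}W$. Imposing $|\beta|=|H|-|S|+1$ leaves exactly this line. So $\tilde E(G)$ is acyclic.

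Now form the double complex with one copy of $\tilde E(G_0)$ for every sequence $G_0\subsetneq\dots\subsetneq G_j$ of plane graphs on $S$. Its second differential is the alternating sum of the omissions of one $G_i$. For a fixed basis element of $\tilde E$, the relevant sequences form the order complex of a poset with a least element. Hence the total complex has the homology of $\tilde E$.

On the other hand, sort by $G_0$. The part of $G_0$ is the tensor product of $\tilde E(G_0)$ with the augmented chain complex of the barycentric subdivision of the link of $G_0$ in the drawing on $S$. The first factor is acyclic if $G_0$ is connected. The second is acyclic if it is not, by Theorem~\ref{t:links} and the remark after its proof. So $\tilde E$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:trees}]
By Lemma~\ref{l:carrier}, we can choose chains $\gamma_S\in\M_S$ of degree $|S|-1$ by induction on $|S|$, such that $\varepsilon(\gamma_{\{s\}})=1$ and
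\[
\partial\gamma_S=\sum_{s\in S}\pm\gamma_{S-s}\qquad\text{for }|S|\ge2,
\]
with the signs of the \v Cech complex. Indeed, the right-hand side is closed, and for $|S|=2$ it lies in the kernel of $\varepsilon$. The $\gamma_S$ form a \v Cech cocycle. It defines a hypercohomology class $\gamma\in\mathbb H^0(\K(2-n))$ with $\varepsilon(\gamma)=1\in H^0(\OO)$.

Let $\K'\subseteq\K$ be the subcomplex given by those $G$ that are contained in a plane graph with at least $2n-3$ edges. The quotient $\K/\K'$ has terms only in degrees $i\le n-3$. For these degrees \eqref{e:euler} gives $H^i(\mathcal S_i(2-n))=0$. Hence $\mathbb H^0((\K/\K')(2-n))=0$, and $\gamma$ comes from $\mathbb H^0(\K'(2-n))$. Multiplying by $\mu=\prod_v y_v^{\delta_v-1}$, we obtain a class in $\mathbb H^0(\K')$ that $\varepsilon$ maps to $\mu$.

For $i\ge1$ we have $H^i(\OO(-i))=H^{i+1}(\OO(-i-1))=0$, and so $H^i(\mathcal S_i)=0$ by \eqref{e:euler}. The hypercohomology spectral sequence therefore shows that $H^0(\K_0')\to\mathbb H^0(\K')$ is surjective. But $H^0(\K'_0)$ consists of the rational linear combinations of the graphs in $\K_0'$. Thus $\mu$ is a linear combination of the monomials of the trees in $\K_0'$. One of these trees has the monomial $\mu$, that is, the degrees $\delta_v$.
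\end{proof}

\section{Crossing-Free Hamiltonian Cycles and Paths}\label{s:ham}

Prescribing degree one at two vertices and degree two elsewhere in Theorem~\ref{t:trees} proves Conjecture~\ref{c:path} in the following stronger form.

\begin{theorem}\label{t:paths}
Let $v\ne w$ be vertices of a simple drawing of $K_n$. Then some crossing-free subdrawing with at least $2n-3$ edges contains a Hamiltonian path from $v$ to $w$.
\end{theorem}

To pass from paths to cycles we double a vertex, as in \cite{towards}, and keep track of the number of edges. This proves Conjectures~\ref{c:cycle} and~\ref{c:dense}.

\begin{theorem}\label{t:cycles}
In every simple drawing $\D$ of $K_n$ with $n\ge3$, some crossing-free subdrawing with at least $2n-3$ edges contains a Hamiltonian cycle.
\end{theorem}

\begin{proof}
Choose a vertex $v$ and a small disc around it that meets only initial segments of the edges at $v$. View this disc as a square that all these edges leave through its top side. Outside the square, replace each edge $va$ by two parallel copies that meet only in $a$. Place $v$ and a new vertex $v'$ at the left and right bottom corners. Using straight segments, join $v$ to the left copies, $v'$ to the right copies, and $v$ to $v'$. This is a simple drawing of $K_{n+1}$. For $a\ne b$, one of the pairs $\{va,v'b\}$ and $\{vb,v'a\}$ crosses inside the square.

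By Theorem~\ref{t:paths}, the new drawing has a plane graph $G$ with at least $2n-1$ edges that contains a Hamiltonian path from $v$ to $v'$. Discard $vv'$ if it is present, and identify each edge $v'a$ with $va$. The result is plane in $\D$, because both copies cross the same edges outside the square as the original. The path becomes a Hamiltonian cycle. At most one vertex is adjacent to both $v$ and $v'$ in $G$, so at least $2n-3$ edges remain.
\end{proof}

The bound $2n-3$ in Theorems~\ref{t:trees}, \ref{t:paths}, and~\ref{t:cycles} is tight, since no plane graph on $n$ points in convex position has more edges.

\section{Conclusion and Open Problems}\label{s:open}

Our proof shows that a crossing-free Hamiltonian cycle exists, but the chains it constructs may have exponential size. For separable drawings, the proof in \cite{separable} gives an explicit recursion.

\begin{problem}
Can a crossing-free Hamiltonian cycle in a simple drawing of $K_n$ be found in polynomial time?
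\end{problem}

Applied to induced subdrawings, Theorem~\ref{t:cycles} yields a crossing-free cycle through any set of at least three vertices. It does not control on which side of the cycle the other vertices lie. The following question has a positive answer for generalized convex drawings \cite{convex} and is asked for separable drawings in \cite{separable}.

\begin{problem}
Does every simple drawing of $K_n$ contain, for each $3\le k\le n$, a crossing-free $k$-cycle with no vertex on one of its sides?
\end{problem}

\begin{thebibliography}{99}

\bibitem{twisted} O.~Aichholzer, A.~Garc\'ia, J.~Tejel, B.~Vogtenhuber, and A.~Weinberger. Twisted ways to find plane structures in simple drawings of complete graphs. \emph{Discrete Comput. Geom.} 71, 2024. arXiv:2203.06143.

\bibitem{towards} O.~Aichholzer, J.~Orthaber, and B.~Vogtenhuber. Towards crossing-free Hamiltonian cycles in simple drawings of complete graphs. \emph{Comput. Geom. Topol.} 3(2), 2024. arXiv:2303.15610.

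\bibitem{separable} O.~Aichholzer, J.~Orthaber, and B.~Vogtenhuber. Separable drawings: extendability and crossing-free Hamiltonian cycles. \emph{J. Graph Algorithms Appl.} 29(3):79--109. arXiv:2410.09922.

\bibitem{convex} H.~Bergold, S.~Felsner, M.~M.~Reddy, J.~Orthaber, and M.~Scheucher. Plane Hamiltonian cycles in convex drawings. \emph{Discrete Comput. Geom.}, 2025. arXiv:2403.12898.

\bibitem{sat} H.~Bergold and M.~Scheucher. Investigating simple drawings of $K_n$ using SAT. arXiv:2504.02650, 2025.

\bibitem{bms} P.~Bose, M.~McAllister, and J.~Snoeyink. Optimal algorithms to embed trees in a point set. \emph{J. Graph Algorithms Appl.} 1(2):1--15, 1997.

\bibitem{clm} W.~Chach\'olski, R.~Levi, and R.~Meshulam. On the topology of complexes of injective words. \emph{J. Appl. Comput. Topol.} 4, 2020.

\bibitem{en} J.~A.~Eagon and D.~G.~Northcott. Ideals defined by matrices and a certain complex associated with them. \emph{Proc. Roy. Soc. London Ser. A} 269:188--204, 1962.

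\bibitem{frv} R.~Fulek and A.~J.~Ruiz-Vargas. Topological graphs: empty triangles and disjoint matchings. In \emph{Proc. SoCG 2013}, pages 259--266.

\bibitem{gpt} A.~Garc\'ia, A.~Pilz, and J.~Tejel. On plane subgraphs of complete topological drawings. \emph{Ars Math. Contemp.} 20, 2021. arXiv:2209.03072.

\bibitem{glp} L.~Gruson, R.~Lazarsfeld, and C.~Peskine. On a theorem of Castelnuovo, and the equations defining space curves. \emph{Invent. Math.} 72:491--506, 1983.

\bibitem{hartshorne} R.~Hartshorne. \emph{Algebraic Geometry}. Springer, 1977.

\bibitem{pst} J.~Pach, J.~Solymosi, and G.~T\'oth. Unavoidable configurations in complete topological graphs. \emph{Discrete Comput. Geom.} 30(2):311--320, 2003.

\bibitem{rafla} N.~H.~Rafla. \emph{The good drawings $D_n$ of the complete graph $K_n$}. PhD thesis, McGill University, 1988.

\bibitem{sukzeng} A.~Suk and J.~Zeng. Unavoidable patterns in complete simple topological graphs. \emph{Discrete Comput. Geom.}, 2024.

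\bibitem{tamura} A.~Tamura and Y.~Tamura. Degree constrained tree embedding into points in the plane. \emph{Inform. Process. Lett.} 44:211--214, 1992.

\end{thebibliography}
\end{document}
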